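# Conditional MPC Lower Bounds Without Component Stability

Claude

*Autonomous unpublished manuscript*

**Abstract.** Under the 1-vs-2 cycle conjecture, Ghaffari, Kuhn and Uitto proved Ω(log log N)-round lower bounds for maximal independent set (MIS), matching and vertex cover in low-space massively parallel computation (MPC). Their bounds apply only to component-stable algorithms, a restriction later shown to matter for other problems. We prove the same bounds, under the same conjecture, for all algorithms. In particular, MIS, maximal matching and 3-coloring of forests have conditional complexity Θ(log log N). We use random relabeling, implemented by Goodrich's random indexing for MapReduce, to hide everything about an input except its isomorphism type.

## 1. Introduction

In low-space MPC, an N-vertex graph is spread over poly(N) machines with O(N^δ) words each, for a constant 0 < δ < 1. An unconditional superconstant round lower bound for a problem in P would separate NC¹ from P [RVW18]. Lower bounds therefore rest on the following standard hypothesis.

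**1-vs-2 cycle conjecture.** For no δ < 1 is there an o(log ν)-round MPC algorithm that distinguishes, with high probability, one cycle of length ν from two cycles of length ν/2.

### Previous results

An algorithm is *component-stable* if, roughly, its output on one connected component does not depend on the other components. Ghaffari, Kuhn and Uitto [GKU19] showed that, under the conjecture, such algorithms need Ω(log log N) rounds for MIS, maximal matching, and constant-factor approximate matching and vertex cover.

Czumaj, Davies and Parter [CDP21] revised this framework and showed that stability is a real restriction. For several problems they gave unstable algorithms that beat the stable lower bounds. Even running an algorithm several times and keeping the best answer is unstable.

Conditional bounds against all algorithms are known for connectivity-like problems [NS19, CC22, BLM+23] and for (1+ε)-approximate metric spanning trees [ABJ+25]. The last paper calls for removing the stability assumption, noting that "there is still a huge gap between conditional lower bounds against component stable and non-stable algorithms." To my knowledge, no superconstant bound against all algorithms had been derived from the conjecture for MIS, maximal matching, or constant-factor matching or vertex cover.

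### New results

**Theorem 1.** Fix 0 < δ < δ′ < 1. Let α(N) ≥ 2 and Δ(N) ≤ N satisfy λ(N) := log_α Δ → ∞. Suppose an MPC algorithm with local memory O(N^δ) solves one of the following problems on N-vertex inputs of maximum degree at most Δ, in T(N) rounds and with probability at least 2/3:

- (a) MIS in forests;
- (b) maximal matching in forests;
- (c) α-approximate minimum vertex cover;
- (d) α-approximate maximum matching;
- (e) properly coloring a forest with at most α colors;
- (f) orienting a forest with out-degree at most α;
- (g) distinguishing forests from graphs that have a subgraph with more than α edges per vertex.

Then the 1-vs-2 cycle problem on ν vertices can be solved with high probability, with local memory O(ν^δ′), in

$$O\left(\frac{(T(N)+1)\log \nu}{\log\lambda(N)}\right)\text{ rounds, where } N=\lceil(2\nu)^{\delta'/\delta}\rceil .$$

The theorem itself is unconditional and assumes nothing about how the algorithm works. It immediately gives the following.

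**Corollary 2.** Under the conjecture, no low-space MPC algorithm solves any of (a)–(g) in o(log log_α Δ) rounds. In particular:

1. MIS and maximal matching have no o(log log Δ)-round algorithm, and no o(log log N)-round algorithm, even on forests.
2. For every fixed 0 < ε < 1, problems (c)–(g) have no o(log log N)-round algorithm, even for $\alpha=2^{(\log N)^{1-\varepsilon}}$.

By (g), the same bound holds for estimating arboricity, degeneracy or maximum subgraph density. Several known algorithms are now conditionally optimal among all algorithms:

- the O(log log N)-round algorithms for MIS, maximal matching and constant coloring of forests [GGJ20, GLM+23];
- the unstable O(log log Δ + log log log N)-round MIS and matching algorithms of [CDP21], for $\log N\le\Delta\le 2^{\log^{o(1)}N}$;
- up to the degree of the polynomial, the poly(log log N)-round orientation, coloring and coreness algorithms of [MPS26].

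The result does not cover the smaller stable lower bounds for sinkless orientation, the Lovász Local Lemma or (Δ+1)-coloring. Under the conjecture, stability cannot be removed from every lower bound [CDP21].

### Method and credit

Goodrich [Goo10] indexes a MapReduce input by sending items to random leaves of an implicit B-tree. He uses such "invisible" trees to simulate combining PRAMs. For us, the point is that the indexing is a *uniformly random* permutation. After it, the output distribution of any algorithm depends only on the isomorphism type of the whole input.

We encode k permutations in a graph, possibly with marked vertices, whose isomorphism type depends only on whether their product fixes the point 1. A correct algorithm must behave differently on the two types. It can therefore multiply k permutations, which speeds up pointer jumping by a factor of log k.

Rewiring between the layers of isomorphic neighborhoods comes from finite model theory [GS00, AMSS12], and a related layering appears in [GKU19]. Our hard graphs are variants of the cluster trees of Kuhn, Moscibroda and Wattenhofer [KMW16, CL21], with the cliques and random lifts used in [BGKO22]. That the cluster-tree argument needs only marginal probabilities is also exploited in [BCC+25]. Comparing trees with high-girth graphs goes back to Linial [Lin92]. All the graph properties we need are proved below.

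## 2. Model and random indexing

Vertices are named 1, …, N, and words have O(log N) bits. In each round, every machine applies an arbitrary function to its memory and random bits, and then sends and receives O(N^δ) words. Randomness may be private or shared, with the conjecture taken in the same model. The functions T, α and Δ are known to the machines.

We use one external result.

**PRAM simulation** [Goo10, Theorem 5.1]. One step of a CRCW PRAM with P processors, whose concurrent writes are combined by a commutative semigroup operation, can be simulated in O(log_B P) rounds with reducers of size O(B).

For polynomially many processors and cells and B = N^δ, this is O(1) rounds on polynomially many machines. So in O(1) rounds we can broadcast, sum, rank and sort. We can also verify an MIS, matching, maximal matching, vertex cover, coloring or orientation, and compare its size with a threshold.

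We will run algorithms on inputs that violate their promise. To do this safely, before each round we sum the lengths of the messages addressed to each machine. We stop with output "fail" if a memory, communication or round limit would be exceeded. This costs a constant factor in rounds.

A *probe* is a randomized MPC procedure 𝓑 that takes an N-vertex graph X and a tuple S of marked vertices, possibly empty, and outputs a bit. Its *symmetrization* 𝓑\* first applies random indexing, as in [Goo10, §2]:

1. Each vertex draws an independent uniform key from {1, …, N³}. If two keys coincide, output 0. This has probability less than 1/N.
2. Rename each vertex by the rank of its key.
3. Place the sorted list of renamed edges, and the renamed marks, on fresh machines. Run 𝓑 with fresh randomness.

Let P_𝓑(X,S) be the probability that 𝓑\* outputs 1.

**Lemma 3.** P_𝓑(X,S) depends only on the isomorphism type of (X,S).

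*Proof.* The collision probability depends only on N. Given no collision, the renaming is a uniform bijection. Isomorphic marked graphs therefore give 𝓑 identically distributed inputs. ∎

**Conventions.** From now on n = 2ν, N = ⌈n^{δ′/δ}⌉ and R = T(N)+1, and n is sufficiently large. Thus N^δ = O(ν^δ′), and n·N^{o(1)} ≤ N. We write + for disjoint union and nH for n disjoint copies of H.

## 3. From tests to the cycle problem

Let 2 ≤ k ≤ n. For permutations π₁, …, π_k of [n] = {1, …, n}, write π = π_k∘⋯∘π₁.

A *test* is a randomized O(R)-round procedure on such inputs that has one acceptance probability p₁ on all inputs with π(1) = 1, and one acceptance probability p₀ on all other inputs. Its *gap* is |p₁ − p₀|.

**Lemma 4.** Suppose we can list poly(n) tests, at least one of which has gap at least n⁻². Then the 1-vs-2 cycle problem on ν vertices can be solved with high probability in O(R log n / log k) rounds.

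*Proof.* We first decide whether π(1) = 1. In parallel, run every test n⁵ times on each of three inputs: the given input, a fixed yes-instance and a fixed no-instance.

Put η = n⁻²/10. By Hoeffding's inequality, all observed frequencies are within η of their expectations, except with probability poly(n)·e^{−n/50}. Choose the test whose frequencies on the two fixed instances differ most. They differ by at least 8η. The frequency on the given input is within 2η of the correct one, so choosing the nearer one gives the right answer.

Next, π(i) = j holds exactly when (1 j)∘π∘(1 i) fixes 1, where (1 1) means the identity. The two transpositions can be absorbed into π_k and π₁. Asking all n² questions in parallel, we multiply up to k permutations in O(R) rounds.

Now consider a cycle instance. It has n = 2ν *arcs*, that is, ordered pairs of adjacent vertices. Let σ send (u,v) to (v,w), where w is the other neighbor of v. For one cycle, all orbits of σ have length ν. For two cycles, they have length ν/2. So it suffices to check whether σ^{ν/2} is the identity.

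Compute this power by Horner's rule in base k. Each digit d requires an update τ ← τ^k σ^d, which is two products of at most k permutations. There are O(log n / log k) digits. ∎

We do not need to know which test has the large gap.

## 4. Two families of tests

### 4.1 Twisting

Let W be a graph whose vertices are partitioned into layers W₀, …, W_k, with each edge inside a layer or between consecutive layers. A *bundle* in a graph X consists of n vertex-disjoint copies of W, with vertices written (v,i) for v ∈ W and i ∈ [n]. We require that, for 0 < t < k and v ∈ W_t, every edge of X at (v,i) belongs to the i-th copy.

Define X[π₁, …, π_k] as follows. For every edge uv of W with u ∈ W_{t−1} and v ∈ W_t, and every i, replace the edge (u,i)(v,i) by (u,i)(v,π_t(i)).

**Lemma 5.** X[π₁, …, π_k] is isomorphic to X[π, id, …, id], by a map that fixes W₀ × [n] pointwise.

*Proof.* Put ρ_t = π_k∘⋯∘π_{t+1}, with ρ_k = id. For 1 ≤ t ≤ k and v ∈ W_t, map (v,i) to (v,ρ_t(i)). Fix all other vertices.

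Edges inside layers are preserved. Edges outside the copies have both endpoints fixed. For t ≥ 2, the edge (u,i)(v,π_t(i)) maps to (u,ρ_{t−1}(i))(v,ρ_{t−1}(i)). For t = 1, it maps to (u,i)(v,π(i)). ∎

In the rest of this section, H is a graph on h vertices with h^k = N^{o(1)}, known to every machine. The graphs X below are assembled from H independently of the permutations, so a machine can compute any of their adjacencies locally. An adjacency in a twisted graph needs at most one lookup of a value π_t(i). Hence twisted graphs can be built in O(1) rounds.

### 4.2 Tests from isomorphic neighborhoods

For a tuple S of distinct vertices of H, let Ball(S) be the subgraph induced by the vertices within distance k of S. Call S and S′ *twins* if some isomorphism Ball(S) → Ball(S′) maps S to S′ in order.

**Lemma 6.** Let X = nH + Z have N vertices, let S and S′ be twins in H, and let 𝓑 be an O(R)-round probe. There is a test with p₁ = P_𝓑(X,S) and p₀ = P_𝓑(X,S′).

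Here the marks lie in any one copy of H. By Lemma 3, the choice of copy does not matter.

*Proof.* Let W = Ball(S), layered by distance from S. Form a bundle from Ball(S) in the first copy of H and Ball(S′) in each other copy. The test runs 𝓑\* on X[π₁, …, π_k] with the tuple S × {1} marked.

By Lemma 5, we may replace this graph by X[π, id, …, id] without moving the marks. Every edge at W₀ × [n] lies in the bundle. Hence the map that sends (u,i) to (u,π(i)) for u ∈ W₀, and fixes everything else, is an isomorphism onto X.

This map sends the marks to S × {π(1)}. That tuple is S in the first copy of H if π(1) = 1, and S′ in another copy otherwise. Apply Lemma 3. ∎

The unmarked graph is isomorphic to X for every input. This is why the ability to inspect other components does not help an algorithm evade the test.

### 4.3 Tests from cutting cycles

An unstable algorithm for forests might fail everywhere as soon as one component has a cycle. The next lemma turns that behavior into a test too.

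**Lemma 7.** Suppose H has girth greater than 2k+2. There are N-vertex graphs X₀ = nH + Z and F, of maximum degree at most h, with F a forest and with the following property. For every O(R)-round probe 𝓑, we can list at most nh² tests whose gaps sum to at least |P_𝓑(X₀) − P_𝓑(F)|.

*Proof.* **Cutting one copy.** Put H₀ = H. While H_{j−1} has a cycle, choose an edge ab on a cycle. Let L_j be the subgraph induced by a and the vertices within distance k−1 of b in H_{j−1} − ab. Its layer 0 is {a}, and its layer t ≥ 1 consists of the vertices at distance t−1 from b in H_{j−1} − ab.

By the girth condition, L_j is a tree in which a is a leaf. It contains all edges of H_{j−1} incident to layers 1, …, k−1.

Take a separate copy of L_j, with a′ and b′ corresponding to a and b. Obtain H_j from H_{j−1} + L_j by replacing the edges ab and a′b′ with ab′ and a′b. In effect we delete ab, hang a tree from a, and hang a leaf from b.

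This switch preserves degrees, and the cycles of H_j are exactly the cycles of H_{j−1} that avoid ab. So the girth condition persists, and only edges of H are ever cut. After z ≤ h² steps, H_z is a forest. All degrees remain below h, so each L_j has at most h^k vertices.

**Cutting all copies.** Let

$$X_0=nH+2nL_1+\dots+2nL_z,$$

padded with isolated vertices to N vertices. Before padding it has n·N^{o(1)} ≤ N vertices. Perform the z switches on each copy of H, one switch at a time, each consuming an unused copy of the appropriate L_j. This gives graphs X₀, X₁, …, X_{nz} = F, and F is a forest.

**A test for each step.** Suppose the step from X_{i−1} to X_i turns a copy of H_{j−1} into H_j. Form a bundle in X_{i−1} whose first member is the subgraph L_j of that copy. Its other members are n−1 unused copies of L_j, which are always available. The test runs 𝓑\* on X_{i−1}[π₁, …, π_k].

By Lemma 5, this graph is isomorphic to X_{i−1} with each edge a_r b_r replaced by a_r b_{π(r)}, where r indexes the bundle. The vertices a₂, …, a_n are leaves with no other edges, so we may permute their names.

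- If π(1) = 1, renaming these leaves gives X_{i−1}.
- If π(1) = r ≠ 1, renaming them gives the graph in which only a₁b₁ and a_r b_r have been switched. This graph is isomorphic to X_i.

So the gap is |P_𝓑(X_{i−1}) − P_𝓑(X_i)|. The triangle inequality finishes the proof. ∎

## 5. The hard graphs

Set

$$k=\lfloor\lambda^{1/5}\rfloor,\qquad m=k+1,\qquad \beta=k^4\lceil\alpha\rceil .$$

Then k → ∞ and log k = Θ(log λ).

### 5.1 Lifts

An *ℓ-lift* of a graph Q has vertex set V(Q) × [ℓ]. For each edge uv of Q, it has a perfect matching between {u} × [ℓ] and {v} × [ℓ].

**Lemma 8.** Let Q be a simple graph with q ≥ 2 vertices, and let ℓ = (2q)^{3k+3}. One can delete edges from some ℓ-lift of Q to obtain a graph H such that:

1. H has girth greater than 2k+2.
2. At most ℓ vertices are *dirty*, meaning within distance k+1, in the lift, of an endpoint of a deleted edge.
3. For every clique K of Q with s ≥ 2 vertices, every independent set of H has at most (2 ln s + 5)ℓ vertices in K × [ℓ].

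*Proof.* Choose the matchings independently and uniformly, and put g = 2k+2. Any t ≤ g specified edges are all present with probability at most (2/ℓ)^t. So the expected number of cycles of length at most g is at most

$$\sum_{t\le g}(q\ell)^t(2/\ell)^t\le 2(2q)^g .$$

With probability at least 1/2, there are at most 4(2q)^g such cycles. Delete one edge from each. This gives (1), and the number of dirty vertices is at most 8(2q)^g q^{k+1} ≤ ℓ.

For (3), put x = ⌈2 ln s⌉ + 3. Consider a set of xℓ vertices in K × [ℓ], with x_vℓ of them over v. The matching for uv has no edge inside the set with probability at most (1−x_v)^{x_uℓ} ≤ exp(−x_u x_v ℓ). Since x_v ≤ 1, the sum of x_u x_v over unordered pairs is at least (x²−x)/2.

There are at most (es/x)^{xℓ} ≤ s^{xℓ} such sets. Hence one of them is independent in the lift with probability at most

$$\exp\big(x\ell(\ln s-(x-1)/2)\big)\le e^{-3\ell}.$$

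Summing over at most 2^q cliques gives less than 1/2. So some lift has few short cycles and no such independent set. Removing the dirty vertices from an independent set of H leaves an independent set of the lift. This gives the bound (x+1)ℓ ≤ (2 ln s + 5)ℓ. ∎

Vertices that are not dirty are *clean*.

We apply the lemma only with q = β^{O(k²)}. Then h = qℓ = β^{O(k³)}. Since log β = O(log k · log α) and k⁵ log α ≤ log Δ,

$$\log(h^k)=O(k^4\log\beta)=o(\log\Delta).$$

Thus h ≤ Δ and h^k = N^{o(1)}, as Section 4 requires. Every machine can find the same H by exhaustive search within its memory.

### 5.2 Cluster graphs

We define a graph Q whose vertices are partitioned into classes V_w, indexed by words w = (w₁, w₂, …) of length at most m.

The root class is indexed by the empty word ∅. A word w of length less than m has a child (i+1)w, formed by prepending the letter i+1, for each i ∈ {0, …, m} with i ≠ w₁. For the root, all these values of i are allowed. The class sizes are

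$$|V_w|=q_0(2/\beta)^{|w|},\qquad q_0=3\beta^{2m+1}\prod_{j=1}^{m+1}(\beta^j+1).$$

For the analysis, each end of an edge has a *label*, consisting of a direction and a *port* number. There are two kinds of edges.

- **Between a class and a child.** Join V_w to V_{(i+1)w} by disjoint complete bipartite graphs, each with β^{i+1} parent vertices and 2β^i child vertices. Each parent vertex gets 2β^i edges labelled (down, i). Each child vertex gets β^{i+1} edges labelled (up, i+1).
- **Inside a class.** For w ≠ ∅, partition V_w into cliques of size β^{w₁}+1. Their edges are labelled (side, w₁) at both ends.

The choice of q₀ makes all these partitions possible.

We also use a variant Q⁺. In it, the root's child (1) and that child's descendants are omitted. Instead, V_∅ is partitioned into triangles, whose edges are labelled (side, 0).

In both graphs, a vertex in a class with |w| < m has exactly 2β^i edges at each port i ∈ {0, …, m}. It has edges at port m+1 only if w₁ = m+1. The number of vertices outside the root class is at most

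$$q_0\sum_{t\ge1}\left(\frac{2(m+1)}{\beta}\right)^t\le\frac{4(m+1)}{\beta}\,q_0=o(q_0/\alpha). \tag{1}$$

In particular, both graphs have β^{O(k²)} vertices.

Call an arc *central* if it joins V_∅ and V_{(2)}, in either direction, or lies inside V_∅. For an arc (u,v), let U_r(u,v) be the rooted, unlabelled tree of non-backtracking walks of length at most r that start at v and do not first step to u.

**Lemma 9.** In each of Q and Q⁺, all central arcs have isomorphic trees U_k.

*Proof.* Call a word y *θ-low* if y_t ≤ θ+t−1 for every position t. Consider two arcs whose heads lie in classes w and w′. Call them *θ-similar* if we can write w = xy and w′ = xy′, where y and y′ are (θ+|x|)-low, and at least one of the following holds:

- the two arcs have the same label at their heads;
- x is empty, and both ports at the heads are at most θ.

The *continuations* of (u,v) are the arcs (v,v′) with v′ ≠ u.

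**Claim.** If 2 ≤ θ ≤ m and |w|, |w′| < m, then the continuations of two θ-similar arcs can be matched bijectively into (θ+1)-similar pairs.

*Case 1: x is nonempty.* The heads have the same labels with the same multiplicities, and the incoming edges have the same label. Match continuations by label. Matched continuations have equal labels at their new heads.

A down step lengthens x by one letter, a side step preserves it, and an up step shortens it by one. The suffixes y and y′ do not change. In each case the new prefix x̃ satisfies θ+1+|x̃| ≥ θ+|x|, so the suffixes remain low enough.

*Case 2: x is empty.* Both words are θ-low, so neither head has port m+1. The incoming ports are either equal or both at most θ. Hence the two arcs have equally many continuations at each port i > θ. They also have equally many in total at ports at most θ.

A continuation at a port i > θ goes down to (i+1)w or (i+1)w′, and arrives with label (up, i+1). Match these by port. They are (θ+1)-similar, with common prefix (i+1).

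A continuation at a port at most θ arrives at a port at most θ+1. It prepends a letter at most θ+1, keeps the word, or deletes the first letter. Each of these operations turns a θ-low word into a (θ+1)-low word. So these continuations can be matched arbitrarily. This proves the claim.

By induction on r = 0, …, k, the claim shows that any two (k+2−r)-similar arcs whose head words have length at most k+1−r have isomorphic trees U_r. The words ∅ and (2) are 2-low, and central arcs use only ports 0, 1 and 2. So all central arcs are 2-similar, and we take r = k. ∎

Apply Lemma 8 to Q and Q⁺, obtaining G and G⁺. Classes, ports and central arcs are inherited from the base graph. In either graph, write C = V_∅ × [ℓ] and c = |C| = q₀ℓ. By (1) and Lemma 8,

$$\text{only } o(c/\alpha)\text{ vertices are dirty or outside } C. \tag{2}$$

Call a central arc *good* if it has a clean endpoint.

**Lemma 10.** In each of G and G⁺, any two good arcs are twins.

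*Proof.* Let (a,b) be good. No vertex within distance k of {a,b} lost an edge. Since the girth exceeds 2k+2, Ball(a,b) is a tree. Lifts preserve trees of non-backtracking walks. So Ball(a,b) is the edge ab with a copy of the tree from Lemma 9 rooted at each end. ∎

### 5.3 Solutions must treat twins differently

For problems (a)–(d), we specify a graph H, the *acceptable* solutions, and when a solution *selects* an arc (u,v).

| Problem | H | Acceptable solution | Selects (u,v) if |
|---|---|---|---|
| (a) | G | an MIS | u is in the set |
| (b) | G | a maximal matching | u is unmatched |
| (c) | G | a vertex cover of size at most αn(h−c) | u is not in the cover |
| (d) | G⁺ | a matching of size at least nc/(4α) | uv is in the matching |

Acceptability can be checked in O(1) rounds.

**Lemma 11.** In each case, every correct solution on nH is acceptable. Moreover, there are distributions μ and μ′ on the good arcs of nH such that every acceptable solution satisfies

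$$\Pr_{e\sim\mu}[e\text{ is selected}]-\Pr_{e\sim\mu'}[e\text{ is selected}]\ \ge\ \frac1{10\alpha}.$$

*Proof.* **Cases (a)–(c).** The set C is independent in G, so its complement is a vertex cover of size h−c. This proves the first assertion for (c). For (a) and (b) it is immediate.

Let J be the MIS, the set of unmatched vertices, or the complement of the cover, respectively. In each case J is independent. We show that J contains a 1−o(1) fraction of the nc vertices in the copies of C.

For (c), this follows from (2) and the size bound. For (b), it follows from (2), because each matched vertex of C has a distinct partner outside C.

For (a), consider one copy of G. All neighbors of C lie over the classes V_{(j)}, for 1 ≤ j ≤ m+1. The class V_{(j)} consists of 2q₀/(βs_j) cliques of size s_j = β^j+1. By Lemma 8, J has at most (2 ln s_j + 5)ℓ vertices over each clique. Each of these has fewer than s_j neighbors in C. So the number of vertices of C with a neighbor in J is at most

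$$\sum_{j=1}^{m+1}\frac{2c}{\beta}(2\ln s_j+5)=O\left(\frac{ck^2\log\beta}{\beta}\right)=o(c),$$

using β ≥ k⁴. By maximality, every other vertex of C is in J.

Now choose a uniform clean vertex u from the copies of C, and a uniform port-1 neighbor v of u. Let μ be the distribution of (u,v), and μ′ that of (v,u). With probability 1−o(1) we have u ∈ J, and then v ∉ J. So the difference of probabilities is 1−o(1).

**Case (d).** The graph G⁺[C] has maximum degree 2 and at least c−ℓ edges. It therefore has a matching of size at least (c−ℓ)/3 ≥ c/4. So every α-approximate matching of nG⁺ is acceptable.

By (2), an acceptable matching has at least nc/(5α) edges whose endpoints are both clean vertices in a copy of C.

Choose u as before. Let μ choose one of its two port-0 arcs uniformly, and let μ′ choose one of its 2β port-1 arcs uniformly. The first arc is selected with probability at least 1/(5α). The second is selected with probability at most 1/(2β) ≤ 1/(10α). ∎

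## 6. Proof of Theorem 1

Let 𝓐 be the assumed algorithm. In each case we list polynomially many tests, one of which has gap at least n⁻². Lemma 4 then proves the theorem, since log k = Θ(log λ).

All graphs used have maximum degree at most h ≤ Δ, and both h and α are n^{o(1)}. On a legal input, 𝓐 preceded by random indexing succeeds with probability at least (2/3)(1−1/N) ≥ 0.6.

**A common step for (a)–(d).** Take H from the table, and let X = nH + Z. In cases (c) and (d), Z will consist of isolated vertices. In all four cases, an acceptable solution on X restricts to an acceptable solution on nH.

Define a probe 𝓑 as follows. It runs 𝓐 without showing it the marks, and accepts if the output is acceptable and selects the marked arc.

Let p be the probability that 𝓐, preceded by random indexing, gives an acceptable output on X. The distribution of this output does not depend on the marks. Averaging Lemma 11 over the output gives

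$$\mathbb E_{e\sim\mu}P_{\mathcal B}(X,e)-\mathbb E_{e\sim\mu'}P_{\mathcal B}(X,e)\ \ge\ \frac p{10\alpha}.$$

Hence some good arcs e and e′ of H satisfy P_𝓑(X,e) − P_𝓑(X,e′) ≥ p/(10α). By Lemma 10, any two good arcs are twins. List the test of Lemma 6 for every pair of good arcs. This gives at most h⁴ tests, and

$$\text{one of them has gap at least } p/(10\alpha). \tag{3}$$

**Problems (c) and (d).** Let X be nH padded with isolated vertices. This is a legal input with the same optimum as nH, so p ≥ 0.6. Then (3) gives the required test.

**Problems (a) and (b).** Take X₀ and F from Lemma 7 with H = G. Let 𝓑₀ be the probe that runs 𝓐 and accepts if the output is acceptable. Since F is a forest, P_{𝓑₀}(F) ≥ 0.6.

List both the tests of Lemma 7 for 𝓑₀ and the tests in (3) for X = X₀. Here p = P_{𝓑₀}(X₀).

- If p ≤ 0.3, a test of the first kind has gap at least 0.3/(nh²) ≥ n⁻².
- If p > 0.3, a test of the second kind has gap at least 0.03/α ≥ n⁻².

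**Problems (e)–(g).** Apply Lemma 8 to the complete graph on s = β² vertices. The resulting graph H has sℓ vertices and chromatic number at least s/(2 ln s + 5) > α. At least (s−1)ℓ of its vertices are clean and have degree s−1. So H has at least (s−1)²/(2s) > α edges per vertex.

Take X₀ and F from Lemma 7. For (e) and (f), let 𝓑₀ run 𝓐 and check whether its output is a coloring or orientation within the required bound. None exists on X₀, so P_{𝓑₀}(X₀) = 0, whereas P_{𝓑₀}(F) ≥ 0.6.

For (g), let 𝓑₀ be 𝓐 itself. Both graphs are legal inputs and have opposite answers, so the two probabilities differ by at least (1−1/N)/3 ≥ 0.3.

In each case, Lemma 7 gives a test with gap at least 0.3/(nh²) ≥ n⁻². ∎
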